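\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{coro*}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ko}{\mathcal{K}^n_{\mathrm{o}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\bc}[1]{\textbf{\cite{#1}}}

\title{Petty's volume inequality for general $L_p$ projection bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Two extremal problems for projection bodies go back to Petty \bc{Petty}. The first asks for the largest volume of the polar projection body of a convex body of given volume, and Petty showed that ellipsoids solve it. Lutwak, Yang, and Zhang \bc{LYZ} (see also \bc{CG}) proved the $L_p$ version of his inequality, and Haberl and Schuster \bc{HS} extended it to the whole family of $L_p$ projection bodies found by Ludwig \bc{Ludwig}. Later developments include an Orlicz version \bc{LYZO} and stability estimates \bc{Bor}. All of these results concern the volume of a \emph{polar} body.

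The second problem asks for the smallest volume of the projection body itself. Petty conjectured that ellipsoids are again extremal, which by the Blaschke--Santal\'o inequality is the stronger statement. After partial results \bc{Ivaki, MS, SZ}, the conjecture was proved in 2026 by Chen, Feng, Li, Xi, and Xu \bc{Chen} for $n=3$ and in a preprint of OpenAI \bc{OAI} for $n\ge4$. Its $L_p$ analogues have been considered as well (see \bc{WL}). However, for $p>1$ we know of only one case where the sharp bound was available: the symmetric $L_2$ projection body, which is always an ellipsoid. In this article we prove the sharp bound for all of Ludwig's operators, with $p$ allowed to grow almost linearly with the dimension. We do so in a form which also strengthens the Haberl--Schuster inequality. We then show that the bound is false for $p>n+4$.

Let $\Ko$ be the set of convex bodies in $\R^n$, $n \geq 3$, having the origin as an interior point. We write $V$ for volume, $B$ for the Euclidean unit ball, $\kappa_n=V(B)$, and $K^*$ for the polar body of $K\in\Ko$. Up to dilation, Ludwig's operators are
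\[
\Pi_{p,\beta}K=\tfrac{1+\beta}{2}\cdot\Pi_p^+K+_p\tfrac{1-\beta}{2}\cdot\Pi_p^-K,\qquad \beta\in[-1,1]
\]
(see (\ref{defpi}) for an explicit formula). They satisfy $\Pi_{p,\beta}B=B$, and $\beta=0$ gives the symmetric operator. With $\Pi^*_{p,\beta}K=(\Pi_{p,\beta}K)^*$, the main theorem of \bc{HS} reads
\begin{equation}\label{hs}
V(K)^{n/p-1}V(\Pi_{p,\beta}^*K)\le\kappa_n^{n/p}.
\end{equation}
For $L\in\Ko$, let $L^s$ be the body of least volume among the bodies $(L-z)^*$, $z\in\operatorname{int}L$. The Blaschke--Santal\'o inequality states that $V(L)V(L^s)\le\kappa_n^2$, with equality only for ellipsoids. Our main result is the following.

\begin{theo}\label{main1}
There is an absolute constant $c>0$ with the following property. Let $n\ge3$, $p\ge1$ and $\beta\in[-1,1]$ satisfy
\begin{equation}\label{range}
\frac{|p-2|}{n}+|\beta|\sqrt{\frac{p-1}{n}}\le\frac{c}{\log n}.
\end{equation}
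Then, for every $K\in\Ko$,
\begin{equation}\label{main}
V(K)^{1-n/p}\,V\big((\Pi_{p,\beta}^*K)^s\big)\ge\kappa_n^{2-n/p}.
\end{equation}
Equality holds if and only if $K$ is an ellipsoid, centered at the origin if $p>1$.
\end{theo}

For $\beta=0$, condition (\ref{range}) covers $1\le p\le cn/\log n$. For arbitrary $\beta$, it covers $1\le p\le c'n/\log^2n$, where $c'>0$ is another absolute constant. Our constant $c$ is small, so in low dimensions (\ref{range}) holds only near $(p,\beta)=(2,0)$. The next result complements it. It rests on an estimate from \bc{OAI} which is not used for Theorem \ref{main1}.

\begin{theo}\label{main2}
Inequality {\rm(\ref{main})} and its equality conditions also hold whenever $n\ge4$, $1\le p\le2$ and $\beta=0$.
\end{theo}

Since $V(L^s)\le V(L^*)$, inequality (\ref{main}) answers both of Petty's problems at once.

\begin{coro*}
Let $n,p,\beta$ be as in Theorem \ref{main1} or Theorem \ref{main2}. If $K\in\Ko$ and $L=\Pi^*_{p,\beta}K$, then
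\begin{equation}\label{petty}
V(K)^{1-n/p}V(\Pi_{p,\beta}K)\ge\kappa_n^{2-n/p}
\end{equation}
and
\begin{equation}\label{hsplus}
V(K)^{n/p-1}V(\Pi_{p,\beta}^*K)\le\kappa_n^{n/p}\,\frac{V(L)V(L^s)}{\kappa_n^2},
\end{equation}
both with the equality conditions of Theorem \ref{main1}.
\end{coro*}

Inequality (\ref{petty}) is the $L_p$ form of Petty's conjecture. Inequality (\ref{hsplus}) is strictly stronger than (\ref{hs}) unless $L$ is an ellipsoid.

As (\ref{hs}) holds for every $p\ge1$, one would like the same to be true of (\ref{petty}). It is not.

\begin{theo}\label{main3}
If $p>n+4$, then there are smooth origin-symmetric convex bodies, arbitrarily close to $B$, for which {\rm(\ref{petty})}, and hence {\rm(\ref{main})}, fails for every $\beta\in[-1,1]$.
\end{theo}

Thus the range of $p$ in Theorem \ref{main1} is optimal up to a factor of order $\log n$ for the symmetric operator, and of order $\log^2n$ for the whole family. We have not been able to close this gap. In particular, we do not know whether (\ref{petty}) holds for $\beta=0$ and all $1\le p\le n+4$.

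Two ideas in the proof of Theorem \ref{main1} are taken from \bc{OAI}. One is to test against the kernel which is optimal for the ball, in that paper $\sgn(u\cdot v)$. The other is to remove the harmonics that correspond to ellipsoids by a choice of affine position. In \bc{OAI} these are applied to gradients of norms. Here they are applied to vector fields produced by a variational problem (Section 4), and the volume is estimated by means of Brownian motion (Section 5). No symmetry is needed in either step.

\section{Background Material}

We collect here the results that will be quoted later. A general reference for convex bodies is \bc{Schneider}. Throughout, $n\ge3$ and $1\le p<\infty$. The letters $C,C_0,C_1$ denote positive absolute constants. Integrals without a specified domain are over $S^{n-1}$, and $\sigma$ is the uniform probability measure on $S^{n-1}$. The norm of $L_q(\sigma)$ is $\|\cdot\|_q$, and $\|\cdot\|$ and $(\cdot\,,\cdot)$ refer to $L_2(\sigma)$.

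Let $h(K,\cdot)$ be the support function of a convex body $K$ and $r(K)=(V(K)/\kappa_n)^{1/n}$ its volume radius. The gauge of $K\in\Ko$ is $g_K=h(K^*,\cdot)$, and $r(K)^n=\int g_K^{-n}\,d\sigma$. By Jensen's inequality,
\begin{equation}\label{jensen}
r(K)\int g_K\,d\sigma\ge1,
\end{equation}
with equality only for balls centered at the origin.

The $L_p$ surface area measure of $K\in\Ko$ is $dS_p(K,\cdot)=h(K,\cdot)^{1-p}\,dS(K,\cdot)$. The $L_p$ Minkowski inequality \bc{Lutwak} states that, for $K,N\in\Ko$,
\begin{equation}\label{mink}
\frac1{n\kappa_n}\int h(N,v)^p\,dS_p(K,v)\ge r(K)^{n-p}r(N)^p.
\end{equation}
For $p>1$, equality holds only if $K$ and $N$ are dilates. By approximation, (\ref{mink}) holds for every compact convex set $N$ containing the origin. For $p=1$ and any such $N$ with interior points, equality holds only if $K$ and $N$ are homothetic.

Put $b_s=\int|u_1|^s\,d\sigma(u)$, so that $b_{s+2}=b_s(s+1)/(s+n)$, and let
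\[
\psi(t)=b_p^{-1}(1+\beta\sgn t)|t|^p,\qquad t\in\R.
\]
The body $\Pi_{p,\beta}K\in\Ko$ is given by
\begin{equation}\label{defpi}
h(\Pi_{p,\beta}K,x)^p=\frac1{n\kappa_n}\int\psi(x\cdot v)\,dS_p(K,v),\qquad x\in\R^n.
\end{equation}
For $A\in\mathrm{GL}(n)$ we have $\Pi_{p,\beta}(AK)=|\det A|^{1/p}A^{-\mathrm T}\Pi_{p,\beta}K$ (see \bc{Ludwig, HS}), and $\Pi_{1,\beta}$ is translation invariant. Hence the left side of (\ref{main}) is $\mathrm{GL}(n)$ invariant, and the ellipsoids named in Theorem \ref{main1} give equality.

Let $\mathcal H_j$ be the space of spherical harmonics of degree $j$. On it, $-\Delta_S$ has the eigenvalue $\lambda_j=j(j+n-2)$. We write $f_j$ for the projection of $f\in L_2(\sigma)$ onto $\mathcal H_j$. A \emph{field} is a square integrable map $Y:S^{n-1}\to\R^n$, and $Y_j$ is defined coordinatewise. The identity field is denoted by $u$. Note that
\begin{equation}\label{lin}
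Y_1(v)=\Big(n\int Y\otimes u\,d\sigma\Big)v .
\end{equation}

By the Funk--Hecke theorem, for $s\ge0$ the integral operator with kernel $(u\cdot v)_+^s$ acts on $\mathcal H_j$ as multiplication by a number $a_j$. Up to a factor independent of $j$, this number is $1/\big(\Gamma(\frac{s-j+2}2)\Gamma(\frac{s+j+n}2)\big)$ (see \bc{Haberl, Rubin}). Hence
\begin{equation}\label{rec}
a_{j+2}=\frac{s-j}{s+n+j}\,a_j.
\end{equation}
The reflected kernel has the multipliers $(-1)^ja_j$, which obey the same recursion.

For $k>0$ and a Lipschitz function $f$ on $S^{n-1}$, define the field $D_kf=fu+k^{-1}\nabla_Sf$. Then $D_kf=\sum_l D_kf_l$ in $L_2$, and $D_k(g^k)=g^{k-1}\nabla g$ for a gauge $g$. If $f\in\mathcal H_l$ is the restriction of the homogeneous harmonic polynomial $P$, then
\begin{equation}\label{split}
D_kf=\frac{l+n+k-2}{k(2l+n-2)}\,\nabla P+\frac{k-l}{k}\Big(Pu-\frac{\nabla P}{2l+n-2}\Big).
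\end{equation}
The two summands have degrees $l-1$ and $l+1$, respectively. Moreover, $\|\nabla P\|^2=l(2l+n-2)\|f\|^2$.

We need Beckner's form \bc{Beckner} of the sharp Hardy--Littlewood--Sobolev inequality: if $1<q<2$ and $1/q+1/q'=1$, then
\begin{equation}\label{beck}
\sum_{j\ge0}\gamma_j^{-1}\|f_j\|^2\le\|f\|_q^2,\qquad \gamma_j=\prod_{i=0}^{j-1}\frac{i+(n-1)/q}{i+(n-1)/q'}.
\end{equation}
From now on, we fix $1/q=0.51$ and $1/q'=0.49$.

Finally, let $(X_t)$ be a standard Brownian motion in $\R^n$. If $F:\R^n\to\R$ is Lipschitz and $(v_t)$ is adapted and square integrable, then
\begin{equation}\label{bd}
\Ex F\Big(X_1+\int_0^1v_t\,dt\Big)\le\log\Ex e^{F(X_1)}+\frac12\,\Ex\int_0^1|v_t|^2\,dt.
\end{equation}
This is one half of the formula of Bou\'e, Dupuis and Borell. It follows from Girsanov's theorem and the duality between entropy and the logarithmic Laplace transform, see \textbf{\cite[\textnormal{Proposition 1}]{Lehec}}.

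\section{$L_p$ Moment Bodies of Vector Fields}

In this section we attach a convex body to each bounded field and find explicit points in it. For a bounded field $Y$, define $\M Y$ by
\[
h(\M Y,x)^p=\int\psi(x\cdot Y(u))\,d\sigma(u),\qquad x\in\R^n.
\]
Since $\psi^{1/p}$ is nonnegative and sublinear, $\M Y$ is a compact convex set containing the origin. Clearly $\M u=B$, and $\M(AY)=A\,\M Y$ for linear $A$. We also put
\[
\varphi(t)=b_p^{-1}(\sgn t+\beta)|t|^{p-1},\qquad (\T Y)(v)=\int\varphi(u\cdot v)Y(u)\,d\sigma(u).
\]

\begin{lemma}\label{points}
If $Y$ is a bounded field, then $(\T Y)(v)\in\M Y$ for every $v\in S^{n-1}$.
\end{lemma}

\begin{proof}
For $t\neq0$ we have $s\varphi(t)\le\psi(s)^{1/p}\psi(t)^{1-1/p}$. Indeed, equality holds if $st>0$, and otherwise the left side is not positive. Since $\int\psi(u\cdot v)\,d\sigma(u)=1$, H\"older's inequality gives, for all $x\in\R^n$,
\begin{equation}\label{holder}
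x\cdot(\T Y)(v)\le\int\psi(x\cdot Y(u))^{1/p}\psi(u\cdot v)^{1-1/p}\,d\sigma(u)\le h(\M Y,x).
\end{equation}
\end{proof}

By (\ref{rec}), we have $(\T Y)_j=\mu_jY_j$, where
\begin{equation}\label{mu}
\mu_0=\beta\,\frac{b_{p-1}}{b_p},\qquad\mu_1=1,\qquad\mu_{j+2}=\frac{p-1-j}{p-1+n+j}\,\mu_j.
\end{equation}
So $\T$ preserves the linear part of a field. To measure how strongly it damps the higher parts, we use the weights
\[
\Lambda_j=\gamma_{j+1}\frac{(j+1)(j+n)}{n},\qquad j\ge2.
\]

\begin{lemma}\label{mult}
Let $\varepsilon$ be the left side of {\rm(\ref{range})}. If $\varepsilon\le1/100$, then $|\mu_j|\Lambda_j\le C_1\varepsilon$ for all $j\ge2$.
\end{lemma}

\begin{proof}
We have $|\mu_3|=|p-2|/(p+n)\le\varepsilon$. Since $b_{p+1}^2\le b_pb_{p+2}$, also
\[
|\mu_2|=|\beta|\,\frac{p-1}{p}\,\frac{b_{p+1}}{b_p}\le|\beta|\,\frac{p-1}{p}\sqrt{\frac{p+1}{n}}\le\varepsilon.
\]
Thus $|\mu_j|\le\varepsilon$ for all $j\ge2$, by (\ref{mu}). As $\gamma_j\le(51/49)^j$, the weights $\Lambda_2,\dots,\Lambda_{21}$ are bounded by an absolute constant. It therefore suffices to show that $|\mu_{j+2}|\Lambda_{j+2}\le|\mu_j|\Lambda_j$ for $j\ge20$. For such $j$,
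\[
\log\frac{\Lambda_{j+2}}{\Lambda_j}\le\frac{0.04\,n}{0.49(j+n)}+\frac2j+\frac2{j+n}\le\frac{4+0.2n}{j+n}\le\frac15.
\]
Put $s=p-1$, so that $|s-1|\le n/100$. If $j<s$, then $|\mu_{j+2}|\le|\mu_j|/100$ and we are done. If $j\ge s$, then $|\mu_{j+2}|\le|\mu_j|\exp\big(-\frac{n+2s}{j+n+s}\big)$. Since $s\le(j+n)/20$ and $n\ge3$,
\[
\frac{n+2s}{j+n+s}\ge\frac{0.98n+2}{1.05(j+n)}\ge\frac{4+0.2n}{j+n}.\qedhere
\]
\end{proof}

Let $\W$ be the Hilbert space of fields $w$ with $w_0=w_1=0$ and
\[
\E(w):=\sum_{j\ge2}\Lambda_j\|w_j\|^2<\infty.
\]
Let $w\in\W$ and $y\in\R^n\setminus\{0\}$. The function $y\cdot(u+w)$ has mean zero, so
\begin{equation}\label{nondeg}
\int\big(y\cdot(u+w)\big)_+d\sigma=\frac12\int|y\cdot(u+w)|\,d\sigma\ge\frac12\int y\cdot(u+w)\,\frac{y\cdot u}{|y|}\,d\sigma=\frac{|y|}{2n}.
\end{equation}

\section{Reduction to Vector Fields}

The first lemma reduces our inequalities to the construction of a single field with a large moment body. It is a variant of the duality between projection and moment bodies on which the class reduction in \bc{LYZ, HS} is based.

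\begin{lemma}\label{reduce}
Let $K\in\Ko$ and let $Y$ be a bounded field with $\int h(\Pi_{p,\beta}K,Y)^p\,d\sigma\le1$. Then
\[
r(K)^{n/p-1}\,r(\M Y)\le1.
\]
If equality holds and $\M Y$ is an ellipsoid, centered at the origin if $p>1$, then $K$ is such an ellipsoid as well.
\end{lemma}

\begin{proof}
By (\ref{defpi}) and Fubini's theorem,
\[
1\ge\int h(\Pi_{p,\beta}K,Y)^p\,d\sigma=\frac1{n\kappa_n}\int h(\M Y,v)^p\,dS_p(K,v).
\]
Now apply (\ref{mink}) and its equality conditions.
\end{proof}

The field will come from a minimization problem that selects an affine position at the same time. For $\theta>0$ and $w\in\W$, consider the positive semidefinite matrix
\[
\Omega(w)=n\theta\sum_{j\ge2}\Lambda_j\int w_j\otimes w_j\,d\sigma,\qquad\operatorname{tr}\Omega(w)=n\theta\,\E(w).
\]

\begin{lemma}\label{position}
Let $L\in\Ko$ and $\theta>0$. There exist $A\in\mathrm{SL}(n)$, $w\in\W$ with $\Omega(w)<I$, and a field $Y$ with values in $AL$, such that $Y\cdot(u+w)=h(AL,u+w)$ almost everywhere and
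\[
Y_1=mJu,\qquad Y_j=-m\theta\Lambda_jJw_j\quad(j\ge2).
\]
Here $m=\int h(AL,u+w)\,d\sigma>0$ and $J=(I-\Omega(w))^{-1}$.
\end{lemma}

\begin{proof}
For $A\in\mathrm{SL}(n)$ and $w\in\W$ with $\Omega(w)<I$, let
\[
\mathcal F(A,w)=\log\int h(AL,u+w)\,d\sigma-\frac1{2n}\log\det(I-\Omega(w)).
\]
The second term is nonnegative. If $\rho B\subseteq L$, then by (\ref{nondeg}) the integral is at least $\rho\|A\|_{\mathrm{op}}/(2n)$. Hence, along a minimizing sequence $(A^i,w^i)$, the matrices $A^i$ are bounded and $\Omega(w^i)\le(1-\eta)I$ for some $\eta>0$. Passing to a subsequence, we may assume that $A^i\to A$, that $w^i\to w$ weakly in $\W$, and that $\Omega(w^i)\to\Omega_\infty$. Since $\Lambda_j\to\infty$, we have $w^i\to w$ in $L_2$, so the integrals converge. For each $x\in\R^n$, the form $w\mapsto x\cdot\Omega(w)x$ is weakly lower semicontinuous, so $\Omega(w)\le\Omega_\infty$. Thus $(A,w)$ is a minimizer.

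Put $Z=u+w$. The functional $H(\zeta)=\int h(AL,\zeta)\,d\sigma$ is convex and continuous on the space of fields. Its subdifferential at $Z$ consists of the fields $Y$ with $Y\in AL$ and $Y\cdot Z=h(AL,Z)$ almost everywhere. Let $P$ be a traceless matrix and let $\xi\in\W$. Comparing $(A,w)$ with $(e^{tP^{\mathrm T}}A,w+t\xi)$ as $t\to0^+$, we obtain for the directional derivative of $H$
\[
H'(Z;PZ+\xi)\ge-m\theta\sum_{j\ge2}\Lambda_j(Jw_j,\xi_j).
\]
The map $(P,\xi)\mapsto PZ+\xi$ is injective, because $(PZ+\xi)_1=Pu$. So the right side is a linear functional of $PZ+\xi$, dominated by the continuous sublinear functional $H'(Z;\cdot)$. By the Hahn--Banach theorem, there is a subgradient $Y$ of $H$ at $Z$ such that
\[
(Y,PZ+\xi)=-m\theta\sum_{j\ge2}\Lambda_j(Jw_j,\xi_j)
\]
for all $P$ and $\xi$.

Taking $P=0$ gives the formula for $Y_j$, $j\ge2$. Taking $\xi=0$ shows that $\int Y\otimes Z\,d\sigma$ is a multiple of $I$, and its trace is $m$. Therefore
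\[
n\int Y\otimes u\,d\sigma=mI-n\int Y\otimes w\,d\sigma=mI+mJ\Omega(w)=mJ,
\]
and (\ref{lin}) yields $Y_1=mJu$.
\end{proof}

\section{Volume and Perturbations of the Identity}

We now show that replacing $u$ by $u+w$ in (\ref{jensen}) causes a loss which is only quadratic in $w$, uniformly over all convex bodies. This is the main estimate of the article and the only source of the logarithm in (\ref{range}). The drift in the second part of the proof follows the martingale method of Eldan, Mikulincer, and Zhai \bc{EMZ}.

\begin{theorem}\label{key}
There is an absolute constant $C_0$ such that, for all $Q\in\Ko$ and $w\in\W$,
\[
r(Q)\int g_Q(u+w)\,d\sigma\ge1-C_0\,\E(w)\log n.
\]
\end{theorem}

\begin{proof}
By approximation and scaling, we may assume that $w$ is a finite sum of spherical harmonics and that $r(Q)=1$. Write $g=g_Q$, $\E=\E(w)$ and $\mathcal I=\int g(u+w)\,d\sigma$. We may also assume that $\mathcal I\le1$. Since $g(x)\ge(y\cdot x)_+$ for $y\in Q^*$, inequality (\ref{nondeg}) gives $Q^*\subseteq2nB$. Thus
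\begin{equation}\label{lip}
g\ \text{is Lipschitz with constant } 2n.
\end{equation}

\emph{Case 1: $\E\le n^{-500}$.} Put $d=\int g\,d\sigma-1\ge0$. From (\ref{lip}) and $\mathcal I\le1$ we get $d\le2n\|w\|\le2n\sqrt{\E}$. In particular, $12d\le(2n)^{-100}$.

Let $\chi(t)=t-1+(t^{-n}-1)/n$. Since $\int g^{-n}\,d\sigma=1$, we have $d=\int\chi(g)\,d\sigma$. The function $\chi$ is convex, $\chi(1)=\chi'(1)=0$, and $\chi''\ge n/6$ on $(0,1+1/n]$. Hence $\chi(t)\ge n(t-1)^2/12$ if $|t-1|\le1/n$, and $\chi(t)\ge|t-1|/12$ otherwise. Write $g-1=f'+f''$ on $S^{n-1}$, where $f'=(g-1)\mathbf 1_{\{|g-1|\le1/n\}}$. Then $\|f'\|^2\le12d/n$, $\|f''\|_1\le12d$ and $|f''|\le2n$. It follows that
\[
\|f''\|_q\le(2n)^{0.49}(12d)^{0.51}\le(12d/n)^{1/2},
\]
and so $\|g-1\|_q\le2(12d/n)^{1/2}$.

Next, $\nabla g=\sum_lD_1g_l$ and $\|D_1g_l\|^2=(1+\lambda_l)\|g_l\|^2$. By (\ref{split}), the field $D_1g_l$ has components only in the degrees $l\pm1$. Also, $\gamma_l(1+\lambda_l)\le n\Lambda_j$ for $l=j\pm1$. The Cauchy--Schwarz inequality and (\ref{beck}) therefore give
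\begin{align*}
|(\nabla g,w)|&\le\sum_{l\ge1}\|g_l\|(1+\lambda_l)^{1/2}\big(\|w_{l-1}\|^2+\|w_{l+1}\|^2\big)^{1/2}\\
&\le\|g-1\|_q\,(2n\E)^{1/2}\le2(24\,d\,\E)^{1/2}\le d+24\E.
\end{align*}
By the convexity of $g$, we conclude that $\mathcal I\ge1+d+(\nabla g,w)\ge1-24\E$.

\emph{Case 2: $\E>n^{-500}$.} Put
\[
\delta=n^{-501},\qquad t_0=1-\delta^2,\qquad a=e^{-1}n^{-500/n},\qquad\alpha=a\sqrt n.
\]
Note that $e^{-501}\le a\le1$. We shall apply (\ref{bd}) to $F(x)=\alpha(|x|-g(x))$.

Since $r(Q)=1$, the symmetric decreasing rearrangement of $e^{-\alpha g}$ is $e^{-\alpha|x|}$. Using the Hardy--Littlewood rearrangement inequality and $\kappa_n\le(2\pi e/n)^{n/2}$, we obtain
\begin{align}
\Ex e^{F(X_1)}&\le(2\pi)^{-n/2}e^{\alpha^2/2}\int_{\R^n}e^{-\alpha g(x)}e^{-(|x|-\alpha)_+^2/2}\,dx\notag\\
&\le(2\pi)^{-n/2}e^{\alpha^2/2}\int_{\R^n}e^{-\alpha|x|}e^{-(|x|-\alpha)_+^2/2}\,dx\label{laplace}\\
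&\le1+(2\pi)^{-n/2}e^{\alpha^2/2}\kappa_n\alpha^n\le1+(ea)^n\le1+\E.\notag
\end{align}

To define the drift, let $W(x)=|x|\,w(x/|x|)$. This map is Lipschitz, $\Ex W(X_{t_0})=0$, and
\[
\Ex\|DW(X_{t_0})\|_{\mathrm{HS}}^2=\sum_{j\ge2}(1+\lambda_j)\|w_j\|^2\le n\E.
\]
By the Clark--Ocone formula, $W(X_{t_0})=\int_0^{t_0}G_s\,dX_s$, where $G_s=\Ex[DW(X_{t_0})\mid X_s]$. In particular, $\Ex\|G_s\|_{\mathrm{HS}}^2\le n\E$. Put
\[
v_t=\int_0^{\min\{t,t_0\}}\frac{G_s}{1-s}\,dX_s,\qquad0\le t\le1.
\]
Interchanging the integrations gives $\int_0^1v_t\,dt=W(X_{t_0})$. By It\^o's isometry,
\begin{equation}\label{cost}
\frac12\,\Ex\int_0^1|v_t|^2\,dt=\frac12\int_0^{t_0}\frac{\Ex\|G_s\|_{\mathrm{HS}}^2}{1-s}\,ds\le501\,n\,\E\log n.
\end{equation}

Let $U=X_1+W(X_{t_0})$ and $\ell=\Ex|X_1|\ge\sqrt n/2$. The increment $X_1-X_{t_0}$ is centered and independent of $X_{t_0}$, and $|u+w|\ge1+u\cdot w$. Together with (\ref{lip}), this yields
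\[
\Ex|U|\ge\sqrt{t_0}\,\ell\int|u+w|\,d\sigma\ge\sqrt{t_0}\,\ell,\qquad\Ex g(U)\le\sqrt{t_0}\,\ell\,\mathcal I+2n\delta\ell.
\]
Inserting these bounds, (\ref{laplace}) and (\ref{cost}) into (\ref{bd}), we arrive at
\[
\alpha\ell\big(\sqrt{t_0}\,(1-\mathcal I)-2n\delta\big)\le\E+501\,n\,\E\log n.
\]
Since $\alpha\ell\ge an/2$, $\sqrt{t_0}\ge1/2$ and $n\delta\le\E$, it follows that $1-\mathcal I\le C\,\E\log n$.
\end{proof}

\section{Proof of the main theorems}

In terms of volume radii, (\ref{main}) reads
\begin{equation}\label{goal}
r(K)^{n/p-1}\le r\big((\Pi^*_{p,\beta}K)^s\big).
\end{equation}
We saw in Section 2 that the stated ellipsoids give equality. So we have to prove (\ref{goal}) and exclude all other cases of equality.

\begin{proof}[Proof of Theorem \ref{main1}]
Put $\theta=2C_0\log n$ and $c=\min\{1/100,\,1/(2C_0C_1)\}$. By (\ref{range}) and Lemma \ref{mult},
\begin{equation}\label{damp}
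\theta\Lambda_j|\mu_j|\le1,\qquad j\ge2.
\end{equation}
Let $z$ be the Santal\'o point of $\Pi_{p,\beta}^*K$ and let $L=\Pi_{p,\beta}^*K-z$, so that $L^*=(\Pi_{p,\beta}^*K)^s$. Take $A,w,Y,m,J$ from Lemma \ref{position}, and put
\[
\eta=\theta\,\E(w)=\tfrac1n\operatorname{tr}\Omega(w)<1,\qquad y=Az,\qquad N=\M(Y+y).
\]
The field $A^{-1}(Y+y)$ takes its values in $\Pi_{p,\beta}^*K$, and its moment body is $A^{-1}N$. So Lemma \ref{reduce} gives
\begin{equation}\label{step1}
r(K)^{n/p-1}\,r(N)\le1.
\end{equation}

We now apply Theorem \ref{key} twice. For the body $(AL)^*$, whose gauge is $h(AL,\cdot)$, it yields
\begin{equation}\label{step2}
m\,r(L^*)\ge1-\eta/2.
\end{equation}
Next, Lemma \ref{position} and (\ref{mu}) show that
\[
\T(Y+y)=x_0+mJ(u+\widetilde w),\qquad x_0=\mu_0(Y_0+y),\qquad\widetilde w=-\sum_{j\ge2}\theta\Lambda_j\mu_jw_j.
\]
By (\ref{damp}), $\E(\widetilde w)\le\E(w)$. By Lemma \ref{points}, the set $Q=(mJ)^{-1}(N-x_0)$ contains $u+\widetilde w(u)$ for almost all $u$. Hence $Q\in\Ko$ by (\ref{nondeg}), and $g_Q(u+\widetilde w)\le1$ almost everywhere. Theorem \ref{key} gives $r(Q)\ge1-\eta/2$. The arithmetic--geometric mean inequality gives $\det(I-\Omega(w))^{1/n}\le1-\eta$. Therefore
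\begin{equation}\label{step3}
r(N)=m(\det J)^{1/n}r(Q)\ge m\,\frac{1-\eta/2}{1-\eta}.
\end{equation}
Multiplying (\ref{step2}) and (\ref{step3}), we obtain
\[
r(N)\,r(L^*)\ge\frac{(1-\eta/2)^2}{1-\eta}=1+\frac{\eta^2}{4(1-\eta)}\ge1.
\]
Together with (\ref{step1}), this proves (\ref{goal}).

Suppose that equality holds in (\ref{goal}). Then $w=0$, and equality holds in (\ref{step1}), (\ref{step2}) and (\ref{step3}). The equality conditions of (\ref{jensen}) give $AL=mB$, and hence $Y=mu$. Moreover, $N$ contains $x_0+mB$ and $r(N)=m$, so $N=x_0+mB$. If $p=1$, Lemma \ref{reduce} now shows that $K$ is an ellipsoid.

Let $p>1$. For every $v\in S^{n-1}$, we have $v\cdot\T(Y+y)(v)=v\cdot x_0+m=h(N,v)$. So equality holds in (\ref{holder}) for the field $Y+y$ and $x=v$. Consequently, the continuous function $t\mapsto\psi(mt+y\cdot v)$ is a multiple of $\psi$ on $[-1,1]$. Taking $t=0$, we find that $\psi(y\cdot v)=0$ for all $v$. Since $\psi(t)+\psi(-t)>0$ for $t\ne0$, this forces $y=0$. Thus $N=mB$, and $K$ is an ellipsoid centered at the origin by Lemma \ref{reduce}.
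\end{proof}

For Theorem \ref{main2}, we follow the scheme of \bc{OAI} more closely and replace Theorem \ref{key} by the following result from \textbf{\cite[\textnormal{Section 4}]{OAI}}. For an even function $f$, write $Rf=f-f_0-f_2$.

\begin{theorem}[OpenAI]\label{norms}
Let $k=1$ if $n=4$ and $k=2$ if $n\ge5$, and put
\[
c_{n,k}=\frac{4(n+2)(n-1+2k)+k^2}{k^2(n+1)(n+3)}.
\]
If $g$ is a norm on $\R^n$ with $\int g^{-n}\,d\sigma=1$, then
\[
c_{n,k}\|R(g^k)\|^2\le\Big(\int g^k\,d\sigma\Big)^2-\Big(\int g^{k-1}\,d\sigma\Big)^2,
\]
and the inequality is strict unless $g=1$ on $S^{n-1}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $k$ be as in Theorem \ref{norms}. The symmetric bilinear form $(\T D_kf,D_k\bar f)$ is rotation invariant, so it equals $\sum_l\nu_l(p)(f_l,\bar f_l)$ for certain numbers $\nu_l(p)$. Here $\nu_0(p)=1$. For even $l\ge2$, (\ref{split}) and (\ref{mu}) give
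\begin{align*}
\nu_l(p)&=\frac{\mu_{l-1}\,l(l+n+k-2)^2+\mu_{l+1}(l-k)^2(l+n-2)}{k^2(2l+n-2)}\\
&=\mu_{l-1}\,\frac{\lambda_l(n-2+2k+p)+k^2p}{k^2(l+n-2+p)}.
\end{align*}
We have $|\nu_4(1)|=c_{n,k}$. For even $l\ge4$, since $n\ge4$,
\[
\frac{|\nu_{l+2}(1)|}{|\nu_l(1)|}\le\frac{l-1}{l+n+1}\cdot\frac{(l+2)(l+n)}{l(l+n-2)}<1.
\]
Now compare $\nu_l(p)$ with $\nu_l(1)$, where $1\le p\le2$ and $l\ge4$. By (\ref{mu}), $|\mu_{l-1}|$ is at most $2-p$ times its value at $p=1$. The numerator $\lambda_l(n-2+2k+p)+k^2p$ is at most $1+(p-1)/4\le\sqrt p$ times its value at $p=1$, and the denominator increases with $p$. Hence
\begin{equation}\label{nu}
|\nu_l(p)|\le(2-p)\sqrt p\,c_{n,k}\le c_{n,k}/\sqrt p,\qquad l=4,6,\dots
\end{equation}

Let $g$ be the gauge of the origin-symmetric body $Q=\Pi_{p,0}K$. By linear invariance, we may assume that $r(Q)=1$ and that $\int g^k\,d\sigma$ is minimal among the $\mathrm{SL}(n)$ images of $Q$. Then $\int g^{k-1}\nabla g\otimes u\,d\sigma$ is a multiple of $I$. By (\ref{lin}) and (\ref{split}), this means that $(g^k)_2=0$. Put
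\[
a=\|g^{k-1}\|_p,\qquad Y=a^{-1}g^{k-1}\nabla g,\qquad N=\M Y.
\]
Since $h(Q,\nabla g)=1$ almost everywhere, $Y$ satisfies the hypothesis of Lemma \ref{reduce}. If $g=1$ on $S^{n-1}$, then $N=B$. As $(Q^*)^s=Q$, it therefore suffices to show that $r(N)>1$ whenever $g$ is not constant on $S^{n-1}$.

The body $N$ is origin-symmetric. It has interior points, because $Y_1$ is a positive multiple of $u$. So Theorem \ref{norms} applies to both $g$ and $\bar g=r(N)g_N$. Let $F=\int g^k\,d\sigma$ and $G=\int g^{k-1}\,d\sigma$, and define $\bar F,\bar G$ in the same way. By (\ref{jensen}), $F,G\ge1$. We claim that
\begin{equation}\label{interp}
F^2-a^2\ge(F^2-G^2)/p.
\end{equation}
For $k=1$ this is clear, since $a=G=1$. For $k=2$, put $t=2-2/p$. H\"older's inequality and $F\le(F^2+G^2)/2$ give
\[
a^2\le G^{2(1-t)}F^t\le(1-t)G^2+tF\le G^2/p+(1-1/p)F^2,
\]
which is (\ref{interp}).

Put $x^2=c_{n,k}\|R(g^k)\|^2/p$ and $\bar x^2=c_{n,k}\|R(\bar g^k)\|^2$, with $x,\bar x\ge0$. By Theorem \ref{norms} and (\ref{interp}), we have $F^2-x^2>a^2$ and $\bar F^2-\bar x^2\ge\bar G^2$. Using Lemma \ref{points} and $h(N,\nabla\bar g)=r(N)$, and then (\ref{nu}) and $(g^k)_2=0$, we obtain
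\begin{align*}
a\,r(N)\,\bar G&\ge\big(\T D_k(g^k),D_k(\bar g^k)\big)\ge F\bar F-x\bar x\\
&\ge\sqrt{(F^2-x^2)(\bar F^2-\bar x^2)}>a\,\bar G.
\end{align*}
Thus $r(N)>1$.
\end{proof}

The counterexamples come from the second variation at the ball.

\begin{proof}[Proof of Theorem \ref{main3}]
Let $f\in\mathcal H_4$ with $\|f\|=1$, and put $\nu=n-1-\lambda_4=-3n-9$. Suppose that $h(Q_t,\cdot)=1+tmf+t^2\xi+O(t^3)$ in $C^2(S^{n-1})$, where $m\in\R$. The formula $r(Q_t)^n=\int h\det(\nabla_S^2h+hI)\,d\sigma$, with $h=h(Q_t,\cdot)$, gives the standard expansion
\begin{equation}\label{second}
\log r(Q_t)=t^2\Big(\int\xi\,d\sigma+\frac{\nu m^2}2\Big)+O(t^3).
\end{equation}

For small $t$, the function $1+tf$ is the support function of a smooth origin-symmetric body $K_t$. By (\ref{second}), $\log r(K_t)=\nu t^2/2+O(t^3)$. The curvature function of $K_t$ has the form $1+t\nu f+t^2s+O(t^3)$. Integrating it against $1+tf$ gives $r(K_t)^n$, and so $\int s\,d\sigma=(n-2)\nu/2$. Hence the density of $S_p(K_t,\cdot)/(n\kappa_n)$ with respect to $\sigma$ is $1+taf+t^2\rho+O(t^3)$, where
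\[
a=\nu+1-p=-(3n+8+p),\qquad\int\rho\,d\sigma=\frac{p(p-1)}2+\frac{(n-2p)\nu}2.
\]
This density is even, so $\Pi_{p,\beta}K_t$ does not depend on $\beta$.

Let $\mathrm C$ be the integral operator with kernel $|u\cdot v|^p/b_p$. It preserves mean values and is bounded on $C^2(S^{n-1})$. By (\ref{rec}), its multiplier on $\mathcal H_4$ is $p(p-2)/((n+p)(n+p+2))$. Thus
\[
h(\Pi_{p,\beta}K_t,\cdot)=1+tmf+t^2\Big(\frac{\mathrm C\rho}p+\frac{1-p}2m^2f^2\Big)+O(t^3),
\]
where
\[
m=\frac{a(p-2)}{(n+p)(n+p+2)}.
\]
Another application of (\ref{second}) yields
\[
\log r(\Pi_{p,\beta}K_t)-\Big(\frac np-1\Big)\log r(K_t)=\frac{3n+8+p}2\,(1-m^2)\,t^2+O(t^3).
\]
Finally,
\[
(3n+8+p)(p-2)-(n+p)(n+p+2)=(n+4)(p-n-4).
\]
So $m^2>1$ if $p>n+4$, and $K_t$ violates (\ref{petty}) for all small $t\ne0$.
\end{proof}

\end{document}
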